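\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\alp}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bfn}{\mathbf n}
\newcommand{\bfd}{\mathbf d}
\newcommand{\bfp}{\mathbf p}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Vortex pairs and anomalous dissipation for the unforced incompressible 3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
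We study unforced $2+\frac12$-dimensional Navier-Stokes flows in which the vertical velocity is carried across infinitely many concentric circles, each of them the orbit of a fast vortex pair. We obtain a single initial datum of finite energy whose solutions lose almost all of their energy in a fixed time, along a sequence of viscosities tending to zero.
\end{abstract}

\section{Introduction}

According to the zeroth law of turbulence, on which Kolmogorov's 1941 theory rests (see \cite{F}), a turbulent flow dissipates kinetic energy at a definite rate however small the viscosity is. We study this law for the Navier-Stokes equations on $\bbT^3=(\bbR/\mathbb Z)^3$ with no external force:
\begin{equation}\label{NS}
\left\{
\begin{aligned}
\rd_t u^\nu+u^\nu\cdot\nb u^\nu+\nb P^\nu&=\nu\Delta u^\nu,\\
\nb\cdot u^\nu&=0,\\
u^\nu(t=0)&=u_0^\nu .
\end{aligned}
\right.
\end{equation}
Our data will not depend on $x_3$. Every such divergence-free datum in $L^2$ has a unique Leray-Hopf solution independent of $x_3$, which we call \emph{the} solution. It is smooth for $t>0$ and satisfies
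\begin{equation}\label{balance}
\frac12\nrm{u^\nu(T)}_{L^2}^2+\nu\int_0^T\nrm{\nb u^\nu}_{L^2}^2\,dt=\frac12\nrm{u_0^\nu}_{L^2}^2 .
\end{equation}
Dissipation is called anomalous if the second term stays bounded from below along a sequence $\nu\to0$. With data that oscillate faster and faster, this already happens for the heat flow $u^{\nu,heat}=e^{\nu t\Delta}u_0^\nu$. The question, as formulated for instance in \cite[Section 1]{BD}, is whether it can happen for data that are precompact in $L^2$, or better still independent of $\nu$. Our main result says that it can.

\begin{theorem}\label{main}
Let $T>0$ and $\beta,\kappa\in(0,1)$. There are $s>0$, $p>1$ and a divergence-free field $u_0\in H^s\cap W^{\beta,p}(\bbT^3)$, independent of $x_3$ and with $\nrm{u_0}_{L^2}=1$, having the following properties.
\begin{itemize}
\item[(i)] For a sequence of viscosities $\nu\to0$, the solutions of \eqref{NS} with the fixed datum $u_0^\nu=u_0$ satisfy
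\begin{equation}\label{anomaly}
\nu\int_0^T\nrm{\nb u^\nu(t)}_{L^2}^2\,dt\ge\frac{1-\kappa}2 .
\end{equation}
\item[(ii)] There are smooth data $u_0^\nu$, with $\nrm{u_0^\nu}_{L^2}=1$ and $u_0^\nu\to u_0$ in $H^s$, for which \eqref{anomaly} holds for every sufficiently small $\nu$.
\end{itemize}
In both cases the heat flow satisfies
\begin{equation}\label{heat}
\nu\int_0^T\nrm{\nb u^{\nu,heat}(t)}_{L^2}^2\,dt\le C\nu^s .
\end{equation}
\end{theorem}

By \eqref{balance}, the bound \eqref{anomaly} means that at most the fraction $\kappa$ of the energy is left at time $T$.

\begin{remark}
The closest earlier result is due to Jeong and Yoneda \cite{JY2}; see also \cite{JY1}, and \cite{LYZ} for a purely diffusive example. For $0<\alp<3/4$ they found smooth data for which \eqref{NS}, unlike the heat flow, loses a fixed part of its energy by the time $t_\nu=\nu^{2\alp/3}$. Their data oscillate at the viscous scale $\nu^{1/2}$ and converge weakly to zero. A statement of that kind follows from (ii) whenever $\nu\ll t_\nu\le1$, hence for all $\alp<3/2$. Indeed, it suffices to consider $u^{\mu\nu}(\mu t,\mu x)$ with $\mu=\lceil T/t_\nu\rceil$.
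\end{remark}

\begin{remark}
To our knowledge, all previous examples on the torus with precompact data use an external force. The first is due to Bru\`e and De Lellis \cite{BD}, and it was refined in \cite{BCCDS,C,CP,L}. Anomalous dissipation of a passive scalar is known for prescribed drifts \cite{DEIJ,CCS,EL,AV}, including weak Euler solutions obtained by convex integration \cite{BSW}. Here the drift has to solve the unforced Navier-Stokes equations, with a viscosity equal to the diffusivity of the scalar.
\end{remark}

\begin{remark}
The restriction $\beta<1$ is sharp for flows independent of $x_3$. If the horizontal datum lies in $W^{1,p}$ with $p>1$, then \cite{CLNS} and the DiPerna-Lions theory \cite{DL} exclude anomalous dissipation. See also \cite{G} for the good behaviour of generic planar $L^2$ data. Our $u_0$ is unbounded, and we prove nothing about a fixed bounded or smooth datum. We also do not know whether (i) holds for every small $\nu$: our viscosities avoid the ranges in which the cores of a pair may merge while the pair still matters.
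\end{remark}

\begin{remark}
Let us describe the mechanism. Two nearby vortices of almost opposite strengths travel at high speed round a large circle. A slow strain hardly deforms this orbit, so it pushes fluid across it, and that fluid is sheared along the circle. We call a family of $M$ such pairs of strength $\Gamma$, on neighbouring concentric circles, a \emph{screen}. Its shear is large when $M\Gamma$ is large, whereas its energy is only about $M\Gamma^2$. Different pairs never meet, which makes the configuration stable. The strain tilts the fluid between two screens, so that successive shears multiply, and infinitely many screens fit into a thin annulus.

Several ingredients have precedents. Mixing stages that accumulate on a surface go back to Aizenman \cite{A}, and sequences of strong transversal shears to \cite{DEIJ,EL}. Fast dipoles are used in a convex integration scheme in \cite{BCK}. The displacement caused by a passing pair is Darwin's drift \cite{D}. Our confinement estimate combines the moment method of \cite{MP,ISG} with the use of the logarithmic energy over long times, as in Meyer \cite{M}. For a single symmetric viscous pair, see \cite{DG}.
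\end{remark}

\medskip
\noindent\textbf{Notations.} We identify $\bbR^2$ with $\mathbb C$. A dot denotes the Euclidean product, $\nb^\perp=i\nb$, and $B(x,r)$ is a disc. The constants in $\lesssim$, $\approx$, $O(\cdot)$, and those called $c$ or $C$, are absolute in Section 2. We write $O(\nu^\infty)$ for a quantity bounded by $C_l\nu^l$ for every $l$.

\section{Proof of the main theorem}

We write $u=(v,\theta)$ and drop the index $\nu$. Then $v(t,x_1,x_2)$ solves the two-dimensional Navier-Stokes equations, while $\theta$ and $\curl v$ both solve
\begin{equation}\label{AD}
\rd_tg+v\cdot\nb g=\nu\Delta g .
\end{equation}
Until the final rescaling we work on $(\bbR/20\mathbb Z)^2$ and on a time interval $[0,T_0]$. Three constants are chosen in turn: a small absolute constant $T_0$, a large integer $A$ depending only on $\beta$, and a large integer $N_1$ depending on $A,\beta,\kappa$.

Let $K(x)=\nb^\perp\log|x|=i/\bar x$. The periodic Biot-Savart kernel with the same singularity is $K_{per}=K+K_{reg}$, where $K_{reg}$ is divergence-free and has constant curl in $B(0,20)$. In particular its components are harmonic there. We shall often use
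\begin{equation}\label{BS}
\nrm{K*g}_{L^\infty}\lesssim\nrm g_{L^1}^{1/2}\nrm g_{L^\infty}^{1/2},\qquad
\Big|\int g\,\nb\phi\cdot(K*g)\Big|\lesssim\nrm{\nb^2\phi}_{L^\infty}\nrm g_{L^1}^2 .
\end{equation}
The second bound follows from the oddness of $K$, and the norm of $\nb^2\phi$ may be taken on any disc containing $\supp g$.

\subsection{Choice of $v_0$}

The vortices come in generations $k=1,2,\dots$. Put $N_{k+1}=N_k^{10^5A}$ and $J=10^9A^2$. The parameters of generation $k$ are $N=N_k$ and
\begin{equation}\label{param}
M=N^{17},\quad \Gamma=N^{-10},\quad \delta=N^{-A},\quad w=M\delta,\quad b=\delta^{20},\quad \sigma=b^3,\quad \eps=b^{15}.
\end{equation}
We attach the index $k$ to them only when necessary. With $\nu_k=b_k^{150}$ we have
\begin{equation}\label{scales}
2/N_{k+1}\le\nu_k^{30},\qquad N_k^{-2J}\le\nu_{k+1}^3\le b_{k+1}^4 .
\end{equation}

Each generation consists of $J$ screens: screen $j\ge1$ belongs to generation $k=\lceil j/J\rceil$. Set
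\[
\tau_j=1/N_k,\qquad r_1=1,\qquad r_{j+1}=r_j+\tau_j,\qquad \tau_*=\sum_j\tau_j\le 2J/N_1 .
\]
Screen $j$ consists of the pairs $\alp=(j,m)$, $1\le m\le M$, to which we assign
\[
R_\alp=r_j+m\delta,\qquad \Gamma_\alp=\Gamma\Big(1+\frac m{M^2}\Big),\qquad \Omega_\alp=\frac{\Gamma_\alp}{2b},\qquad h_\alp=\frac{2\pi}{\Omega_\alp}\approx N^{10}b .
\]
The pair $\alp$ consists of two vortices $a=\alp\pm$, with initial positions and strengths
\[
z_{\alp\pm}(0)=R_\alp\pm b,\qquad \gamma_{\alp\pm}=\mp\Gamma_\alp(R_\alp\mp b).
\]
Two such point vortices, alone in the plane, rotate about the origin with angular velocity $\Omega_\alp$. The strain is supplied by one more vortex $a=0$, with $z_0(0)=5$ and $\gamma_0=1$, which we count in generation $1$. Let $f_a(0)=(\pi\eps^2)^{-1}\mathbf 1_{B(z_a(0),\eps)}$ and
\[
v_{0,n}=\sum_{a\text{ of generation }\le n}\gamma_aK_{per}*f_a(0),\qquad v_0=\lim_{n\to\infty}v_{0,n}.
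\]

Let us check the convergence. Within distance $4b$ of its midpoint, the velocity of a pair is $O(\Gamma/\max\{\eps,\min_\pm|x-z_{\alp\pm}|\})$. At a greater distance $d$ it is $O(\Gamma b/d^2)$. The discs of radius $\delta/2$ about the midpoints are disjoint. Hence the velocity $v^{(k)}$ of all pairs of generation $k$ satisfies
\begin{equation}\label{L2}
\nrm{v^{(k)}}_{L^2}\le C\big(JM\Gamma^2\log(1/\eps)\big)^{1/2}+CJMb/\delta\le 1/N_k .
\end{equation}
Also $\nrm{v^{(k)}}_{H^1}\le\eps^{-2}=N^{600A}$, so $v_{0,n}$ converges in $H^s$ with $s=1/(1200A)$. For $1<p<2$, the same pointwise bounds and the Calder\'on-Zygmund inequality give
\[
\nrm{v^{(k)}}_{L^p}\le C_pJN^7b^{2/p-1},\qquad \nrm{v^{(k)}}_{W^{1,p}}\le C_pJN^7b^{-30(1-1/p)} .
\]
For $p$ close to $1$, depending on $\beta$, interpolation gives $\nrm{v^{(k)}}_{W^{\beta,p}}\le C_{\beta}JN^7b^{(1-\beta)/2}$. This is summable when $A$ is large. Thus $v_0\in H^s\cap W^{\beta,p}$.

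The vortex $a=0$ has a logarithmically large energy, so that $\nrm{v_{0,n}}_{L^2}^2\lesssim\log(1/\eps_1)$. This does no harm, because \eqref{AD} is linear and we may give $\theta$ a much larger amplitude.

\subsection{Choice of $\theta_0$}

Let $V_0=K_{per}(\cdot-5)$ and
\[
G(r,\vartheta)=\big(V_0(re^{i\vartheta})-V_0(0)\big)\cdot e^{i\vartheta}.
\]
Up to a rigid rotation about the origin, $V_0$ is the conjugate of a meromorphic function $g$ with a pole at $5$. On $|x|=1$ we have $G=\re[x(g(x)-g(0))]$. This function has mean zero, and it does not vanish identically since $g$ is not constant. We may therefore fix a point $x_0$ with $|x_0|=1$, a small disc $\mathcal B$ centred at $x_0$, and $c_0>0$ such that
\begin{equation}\label{twist}
G\ge3c_0,\qquad|\rd_\vartheta G|\ge3c_0\qquad\text{on }\mathcal B .
\end{equation}
Fix a nonzero smooth function $\phi_0$, with $|\phi_0|\le1$, supported in $B\big((1-c_0T_0/4)x_0,\,c_0T_0/8\big)$. We set
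\[
\theta_0(x)=\phi_0(x)\cos\big(\lambda\,(ix_0)\cdot x\big),\qquad\lambda=b_1^{-4}.
\]
Note that $\nrm{\theta_0}_{L^2}\approx1$. The theorem will follow from the next statement.

\begin{proposition}\label{prop}
Let $n\ge1$ and $\nu_{n+1}\le\nu\le\nu_n$. Let $v'$ solve the two-dimensional Navier-Stokes equations with a mean-zero datum such that $\nrm{v'(0)-v_{0,n}}_{L^2}\le\nu^{30}$. Then the solution $\theta$ of \eqref{AD} with drift $v'$ and datum $\theta_0$ satisfies $\nrm{\theta(T_0)}_{L^2}^2\lesssim\tau_*$.
\end{proposition}

We fix such $n,\nu,v'$. From now on only vortices of generation at most $n$ are considered. There are fewer than $\nu^{-1}$ of them, and $\nu\le b^{150}=\eps^{10}$ for each.

\subsection{Difference estimate}

We use three standard facts about \eqref{AD} with a divergence-free drift. They are the maximum principle, Nash's bound $\nrm{g(t)}_{L^\infty}\lesssim(\nu t)^{-1/2}\nrm{g(0)}_{L^2}$ for mean-zero $g$, and the rescaled interior gradient estimate
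\begin{equation}\label{grad}
\nrm{\nb g(t)}_{L^\infty}\lesssim\frac Q\nu\nrm{g(t-\nu/Q^2)}_{L^\infty}\qquad\text{if }|v|\le Q\text{ on }[t-\nu/Q^2,t].
\end{equation}

Let $v^n$ be the Navier-Stokes solution with datum $v_{0,n}$. Its vorticity, and hence $v^n$ itself, is $O(\eps_n^{-2})=O(\nu^{-1/5})$. Put $t_0=\nu^2$. The energy estimate
\[
\frac d{dt}\nrm{v'-v^n}_{L^2}^2\le\nu^{-1}\nrm{v^n}_{L^\infty}^2\nrm{v'-v^n}_{L^2}^2
\]
gives $\nrm{(v'-v^n)(t_0)}_{L^2}\le2\nu^{30}$. Since $\nrm{v'(0)}_{L^2}\le\nu^{-1/4}$, the energy balance and Nash's bound give $|\curl v'|+|v'|\lesssim\nu^{-1/4}(\nu t_0)^{-1}$ for $t\ge t_0/2$. By \eqref{grad}, both vorticities have gradient $O(\nu^{-8})$ at time $t_0$. Mollifying at the scale $\nu^{12}$, we conclude that
\begin{equation}\label{curl}
\nrm{\curl(v'-v^n)(t_0)}_{L^\infty}\lesssim\nu^{12}\nu^{-8}+\nu^{-24}\nu^{30}\lesssim\nu^4 .
\end{equation}

Let $v$ denote $v^n$ on $[0,t_0)$ and $v'$ on $[t_0,T_0]$. By \eqref{curl} and the maximum principle, $|v|\lesssim\nu^{-1/5}$ at all times. Let $f_a$ solve \eqref{AD} \emph{on $\bbR^2$}, with the periodic drift $v$ and the datum $f_a(0)$. It is a probability density, and its periodization is at most $(\pi\eps^2)^{-1}$. By linearity of \eqref{AD},
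\begin{equation}\label{split}
v=\sum_a\gamma_aK_{per}*f_a+v_{rem},
\end{equation}
where $v_{rem}=0$ before $t_0$, and afterwards $\curl v_{rem}$ solves \eqref{AD} with the datum in \eqref{curl}. Thus $|v_{rem}|\lesssim\nu^4$. For $t\ge2t_0$, estimate \eqref{grad} with $Q=\nu^{-1}$ gives
\begin{equation}\label{smooth}
\nrm{v_{rem}}_{C^1}\lesssim\nu^2,\qquad\nrm{\nb\theta}_{L^\infty}\lesssim\nu^{-2},
\end{equation}
and shows that the periodization of $f_a$ is $O(\nu^{-3})$ in $C^1$. Finally, the energy estimate for $\theta-\theta_0$ yields
\begin{equation}\label{layer}
\nrm{\theta(2t_0)-\theta_0}_{L^2}\le2t_0\big(\nrm{v'(0)}_{L^2}\nrm{\nb\theta_0}_{L^\infty}+\nu\nrm{\Delta\theta_0}_{L^2}\big)\le\nu .
\end{equation}

\subsection{Confinement estimate}

Let $z_a(t)=\int xf_a\,dx$ and $\tilde f_a=\chi((x-z_a)/\sigma)f_a$, where $\chi$ is a cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Define
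\[
u_\alp=\sum_\pm\gamma_{\alp\pm}K*\tilde f_{\alp\pm},\qquad V=K*\tilde f_0+\sum_a\gamma_aK_{reg}*\tilde f_a,\qquad\hat v=V+\sum_\alp u_\alp .
\]
The common centre of the orbits will be the solution of $\dot Z=V(t,Z)$, $Z(0)=0$. From now on $(r,\vartheta)$ are polar coordinates about $Z(t)$. We describe a pair by
\[
z_\alp=\frac{z_{\alp+}+z_{\alp-}}2,\qquad q_\alp=\frac{R_\alp}{2b}(z_{\alp+}-z_{\alp-}),\qquad Z_\alp=z_\alp-q_\alp .
\]
Its instantaneous orbit has centre $Z_\alp$ and radius $|q_\alp|$. We put $E_\alp=|Z_\alp-Z|+\big||q_\alp|-R_\alp\big|$.

\begin{lemma}\label{confine}
On $[0,T_0]$, for all vortices $a$ and pairs $\alp$,
\begin{equation}\label{boot}
\int_{|x-z_a|>\sigma}f_a\le e^{-\nu^{-1/2}},\qquad E_\alp\le b^{1/2},\qquad|Z|+|z_0-5|\le\frac1{10}.
\end{equation}
Moreover $\int|x-z_a|^2f_a\lesssim\eps^2$ and $E_\alp\lesssim b^{2/3}$. The derivatives of $Z_\alp$ and $|q_\alp|$ are $O(1)$, that of $\arg q_\alp$ is $\Omega_\alp(1+O(b^{2/3}))$, and with $h=h_\alp$,
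\begin{equation}\label{incr}
\big|Z_\alp(t+h)-Z_\alp(t)-h\dot Z(t)\big|+\big||q_\alp(t+h)|-|q_\alp(t)|\big|\lesssim hb^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand sides in \eqref{boot} are continuous and vanish at $t=0$. So it suffices to assume \eqref{boot} on an initial interval, and to prove there the remaining claims and strict inequality in \eqref{boot}.

\medskip
\emph{Step 1: the ambient fields.} The bound on $v$ gives $\int|x|^4f_a\lesssim\nu^{-1}$. By Cauchy-Schwarz, $(1+|x|^2)f_a$ has integral $O(\nu^\infty)$ outside $B(z_a,\sigma)$. All terms below that come from this region, including derivatives of the cutoff, are therefore $O(\nu^\infty)$. By interpolation, the periodization of $f_a-\tilde f_a$ is $O(\nu^\infty)$ in $L^4$, and also in $C^{1/2}$ for $t\ge2t_0$. So \eqref{split} gives
\begin{equation}\label{vhat}
v=\hat v+O(\nu)\quad\text{on }B(0,7),\text{ uniformly, and in }C^1\text{ for }t\ge2t_0 .
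\end{equation}
A pair has diameter $O(b)$ and total strength $O(\Gamma b)$. Hence, for $x\in B(0,7)$ and $l\le3$,
\begin{equation}\label{far}
|\nb^lu_\alp(x)|\lesssim\Gamma b\,|x-z_\alp|^{-2-l}\qquad\text{if }|x-z_\alp|\ge4b .
\end{equation}
Since $JMb\delta^{-5}\ll b^{2/3}$, we obtain, summing over the pairs of one generation $k$,
\begin{equation}\label{sumfar}
\sum_{\alp:\ |x-z_\alp|\ge\delta_k/3}|\nb^lu_\alp(x)|\le b_k^{2/3}.
\end{equation}
The radii of two pairs of generations $k,k'$ differ by at least $\max\{\delta_k,\delta_{k'}\}$. Thus $U_\alp=\hat v-u_\alp$ is $O(1)$ in $C^3$ on the annulus $\mathcal A_\alp=\{|r-R_\alp|\le\delta/2\}$.

To bound time derivatives, we test \eqref{AD} against a smooth $\phi$ and use \eqref{BS} for the self-interaction. With norms taken on $B(z_a,2\sigma)$ and on $B(z_\alp,4b)$ respectively, we find
\begin{equation}\label{weak}
\Big|\frac d{dt}\int\phi\tilde f_a\Big|\lesssim\nrm\phi_{C^2}+b^{-1}\nrm\phi_{C^1},\qquad
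\Big|\frac d{dt}\sum_\pm\gamma_{\alp\pm}\int\phi\tilde f_{\alp\pm}\Big|\lesssim\Gamma^2\nrm\phi_{C^2}.
\end{equation}
For the second bound we apply \eqref{BS} to the whole pair; the field $U_\alp$ contributes $O(\Gamma b\nrm\phi_{C^2})$. For $a=0$ the first bound holds without the factor $b^{-1}$. As $\sum_\alp\Gamma_\alp^2\le1$, taking derivatives of the kernels for $\phi$ gives
\begin{equation}\label{time}
\nrm{\rd_tU_\alp}_{C^1(\mathcal A_\alp)}\lesssim\delta^{-4},\qquad\nrm{\rd_tV}_{C^3(B(0,2))}\lesssim1,\qquad\nrm{V-V_0}_{C^3(B(0,2))}\lesssim t+b_1^{2/3}.
\end{equation}
A vortex does not move its own centre of mass, so $|\dot z_0|+|\dot Z|\lesssim1$. This improves the last bound in \eqref{boot} if $T_0$ is small.

\medskip
\emph{Step 2: the moment of inertia.} Fix a vortex, drop its index, and use the variable $y=x-z(t)$. Put $I=\int|y|^2f$ and $I_*=\sup_tI$, so that $\eps^2/2\le I_*\le2\sigma^2$. Let $F=\hat v-\gamma K*\tilde f$. By Step 1, on $B(z,b)$ we have $|\nb^lF|\lesssim b^{-1-l}$ for $l\le2$, and $|\rd_t\nb F|\lesssim b^{-4}$. Since $\int yf=0$,
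\begin{equation}\label{zdot}
\dot z=\int vf=F(t,z)-e(t),\qquad|e|\lesssim b^{-3}I+\nu .
\end{equation}
Define $\psi$ by $\nb^\perp\psi(t,y)=F(t,z+y)-F(t,z)$ and $\psi(t,0)=0$. Then $|\nb^l\psi|\lesssim b^{-2}|y|^{2-l}$ for $l\le2$, and $|\rd_t\psi|\lesssim b^{-4}|y|^2$. For $|y|\le2\sigma$ the drift in the moving frame is
\begin{equation}\label{drift}
v-\dot z=\nb^\perp\big(\gamma\log|\cdot|*f+\psi\big)+e+O(\nu).
\end{equation}
Let $\mathcal L(f)=\iint\log|y-y'|f(y)f(y')$, and differentiate $\frac\gamma2\mathcal L(f)+\int\psi\tilde f$ in time. The first term of \eqref{drift} drops out. The constant vector $e$ does not affect $\mathcal L$, and it contributes $O(|e|b^{-2}\sigma)$ through $\psi$. The error $O(\nu)$ and the viscosity contribute $O(\nu\eps^{-2})$, and $\rd_t\psi$ contributes $O(b^{-4}I)$. The derivative is thus $O(b^{-4}I_*)$. Since $b\le|\gamma|\le1$, we get
\begin{equation}\label{deficit}
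\mathcal D:=\mathcal L(f(t))-\mathcal L(f(0))\lesssim b^{-5}I_*\lesssim b .
\end{equation}

We claim that the mass of $f$ outside some disc $B(y_0,C\eps)$ is at most $\mathcal D$. To see this, rescale to $\eps=1$, so that $f\le1/\pi$, and put $\mathcal L_0=\mathcal L(f(0))$. The negative part of $\log|y-\cdot|$ has integral at most $1/2$ against $f$. As $\mathcal L(f)\le C$, some disc $B(y_0,C_1)$ carries half of the mass. Let $f_1$ be the restriction of $f$ to $B(y_0,C_2)$, where $C_2>C_1+1$, and let $1-\mu$ be its mass. Among functions with values in $[0,1/\pi]$ and given mass, $\mathcal L$ is minimized by $1/\pi$ times the indicator of a disc. This follows from the Riesz rearrangement inequality and the bathtub principle \cite{LL}. Therefore $\mathcal L(f_1)\ge\mathcal L_0-C\mu$, and
\[
\mathcal L(f)=\mathcal L(f_1)+\int(f-f_1)\,\log|\cdot|*(f+f_1)\ge\mathcal L_0+\mu\big(\log(C_2-C_1)-1-C\big).
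\]
A large $C_2$ proves the claim.

In the original scale, $|y_0|\le2\sigma$ by \eqref{boot}. So \eqref{deficit} gives
\[
I\le\int|y-y_0|^2f\lesssim\eps^2+\sigma^2\mathcal D\lesssim\eps^2+bI_*,
\]
and hence $I_*\lesssim\eps^2$.

\medskip
\emph{Step 3: the tail.} For $|y|\le\sigma$ let $P=\sigma^{-1}|y|e^{\psi/\gamma}-t$. If $T_0$ is small, then $|P-|y|/\sigma|\le1/100$. On $\sigma/20\le|y|\le\sigma$ we have $|\nb^lP|\lesssim\sigma^{-l}$ for $l\le2$, $\rd_tP=-1+O(b)$, and $(\gamma K+\nb^\perp\psi)\cdot\nb P=0$. By \eqref{drift}, on this annulus
\begin{equation}\label{gen}
\big(\rd_t+(v-\dot z)\cdot\nb+\nu\Delta\big)P\le-\tfrac12+\gamma(K*f-K)\cdot\nb P .
\end{equation}
Let $\phi$ be a smooth nondecreasing function of $P$, equal to $0$ for $P\le1/8$ and to $1$ for $P\ge1/7$, and extended by $1$ for $|y|\ge\sigma$. Its gradient is supported in $\sigma/10\le|y|\le\sigma/6$. Split $f=f_1+f_2$, where now $f_1$ is the part in $|y|\le\sigma/20$. Then $\nrm{f_2}_{L^1}\lesssim\eps^2\sigma^{-2}$ and $|\int yf_1|\lesssim\eps^2\sigma^{-1}$. Taylor expansion gives $|K*f_1-K|\lesssim\eps^2\sigma^{-3}$ for $|y|\ge\sigma/10$. Using \eqref{gen}, and \eqref{BS} for $f_2$, we obtain
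\[
\frac d{dt}\int\phi f\le\gamma\int f_2\,\nb\phi\cdot(K*f_1-K+K*f_2)+C\nu\sigma^{-2}\lesssim\eps^4\sigma^{-6}.
\]
So the mass in $|y|\ge\sigma/6$ is $O(\eps^4\sigma^{-6})$. We split $f$ again, this time at the radius $\sigma/6$, and apply the first bound in \eqref{BS} to the outer part. This gives
\[
|K*f-K|\lesssim\eps\sigma^{-3}=\sigma^2\qquad\text{for }|y|\ge\sigma/3 .
\]
Hence the right-hand side of \eqref{gen} is negative on $\sigma/3\le|y|\le\sigma$.

Now $f$ is the law of a diffusion with drift $v-\dot z$ that starts in $B(0,\eps)$. To reach $|y|=\sigma$, it must cross this annulus, and by It\^o's formula the martingale part of $P$ must then gain at least $1/2$. That martingale, with its integrand restricted to the annulus, has quadratic variation $O(\nu\sigma^{-2})$. The probability of a crossing is therefore at most $2e^{-c\sigma^2/\nu}$. Since $\sigma^2\ge\nu^{1/25}$, this improves the first bound in \eqref{boot}.

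\medskip
\emph{Step 4: the orbits.} By \eqref{zdot} and Step 2,
\[
\dot z_{\alp\pm}=\gamma_{\alp\mp}K(z_{\alp\pm}-z_{\alp\mp})+U_\alp(z_{\alp\pm})+O(b^{27}).
\]
In terms of $q_\alp$ and $Z_\alp$ this becomes
\begin{equation}\label{ode}
\begin{split}
\dot q_\alp&=i\Omega_\alp R_\alp^2/\bar q_\alp+(q_\alp\cdot\nb)U_\alp(z_\alp)+O(b),\\
\dot Z_\alp&=U_\alp(z_\alp)-(q_\alp\cdot\nb)U_\alp(z_\alp)+O(b).
\end{split}
\end{equation}
Thus $Z_\alp$ and $|q_\alp|$ have bounded derivatives, and $\frac d{dt}\arg q_\alp=\Omega_\alp R_\alp^2/|q_\alp|^2+O(1)$. During $[t,t+h]$, the point $z_\alp$ therefore goes once round the circle $|x-Z(t)|=R_\alp$ at constant speed, up to an error $O(E_\alp(t)+h)$. Denote the mean over this circle at time $t$ by $\langle\cdot\rangle$. By \eqref{time}, the increments of $|q_\alp|$ and $Z_\alp$ are
\[
h\,\rd_r\langle U_\alp\cdot e^{i\vartheta}\rangle\qquad\text{and}\qquad h\,(1-r\rd_r)\langle U_\alp\rangle,
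\]
up to errors $O(hE_\alp(t)+h^2\delta^{-4})$.

The first expression vanishes, because $U_\alp$ has no flux through circles. As for the second, $\langle V\rangle=V(Z)$ by harmonicity. Moreover $\langle K(\cdot-x')\rangle$ equals $0$ if $x'$ is inside the circle, and $K(Z-x')$ if it is outside. So $\langle U_\alp\rangle$ is locally independent of the radius. The pairs outside the circle belong to the generation of $\alp$ or to later ones, and \eqref{sumfar} gives $\langle U_\alp\rangle=\dot Z+O(b^{2/3})$.

Since $h\delta^{-4}\le b^{2/3}$, the left-hand side of \eqref{incr} is $O(hE_\alp(t)+hb^{2/3})$. As $\ddot Z=O(1)$, it follows that $E_\alp(t+h)\le(1+Ch)E_\alp(t)+Chb^{2/3}$. Also $E_\alp\lesssim h$ on $[0,h]$. Iteration gives $E_\alp\lesssim b^{2/3}$, which completes the proof.
\end{proof}

In particular, the estimates of Step 1 hold on all of $[0,T_0]$.

\subsection{Passage of a single pair}

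Seen from a pair, at the scale $b$, the fluid will be shown to follow the steady field
\[
\mathcal F(\zeta)=-i-\frac{4i}{\bar\zeta^2-1}=-\nb^\perp\Psi,\qquad\Psi(\zeta)=\zeta_1-2\log\frac{|\zeta+1|}{|\zeta-1|},
\]
where $\zeta=\zeta_1+i\zeta_2$. We write $\mathsf S(d)$ for the shear $\zeta\mapsto\zeta+id\re\zeta$.

\begin{lemma}\label{scatter}
There is an even function $D\in C^\infty(\bbR\setminus\{0\})$ satisfying
\begin{equation}\label{D}
\begin{gathered}
|D(\eta)|\lesssim|\eta|^{-1},\qquad|D'(\eta)|\lesssim\min\{|\eta|^{-1},\eta^{-2}\},\qquad|D''(\eta)|\lesssim\eta^{-2},\\
D''(\eta)\ge c\eta^{-2}\quad\text{for }0<|\eta|\le c,
\end{gathered}
\end{equation}
and having the following property. Let $N$ be large, $\Lambda=N^{300}$, $N^{-9}\le|\eta|\le N^{130}$ and $|\eta'|\le N^{130}$. Let $d\zeta/ds=\mathcal F(\zeta)$ on $[-\Lambda,\Lambda]$, with $\zeta(-\Lambda)=\eta+i(\eta'+\Lambda)$. Then $|\zeta\pm1|\gtrsim1$, $\int(1+|\zeta|)^{-3}ds\lesssim\log N$, and
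\[
\zeta(\Lambda)=\eta+i\big(\eta'-\Lambda+D(\eta)\big)+O(N^{-270}),\qquad
\frac{\rd\zeta(\Lambda)}{\rd\zeta(-\Lambda)}=\mathsf S(D'(\eta))+O(N^{-270}).
\]
\end{lemma}

\begin{proof}
By the symmetry $\zeta\mapsto-\bar\zeta$ we may take $\eta>0$. In the right half-plane, the level set $\Psi=\eta$ is given by $\zeta_1=\eta+y$ with $y>0$ and
\[
\zeta_2^2=Q(y,\eta):=2(y+\eta)\coth(y/2)-(y+\eta)^2-1 .
\]
For $\eta\ge0$, the function $Q/\zeta_1=2\coth(y/2)-\zeta_1-1/\zeta_1$ is positive where $\zeta_1\le1$, and it has negative $y$-derivative where $\zeta_1\ge1$. So $Q$ has a single zero $y_*(\eta)$, which is simple. For $\eta>0$ the level set is thus one curve from $\eta+i\infty$ to $\eta-i\infty$. It avoids the zeros $\pm i\sqrt3$ of $\mathcal F$. It also avoids a fixed neighbourhood of $1$, in which $\Psi<0$. The area between this curve and its asymptote is
\[
Y(\eta)=2\int_0^{y_*}\sqrt Q\,dy,
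\]
and we put $D=Y'$.

Near $(0,0)$ the function $yQ=3y+4\eta+O(|y|^3+|\eta|^3)$ is analytic. We can therefore write it as $(y+\omega(\eta))g(y,\eta)^2$, with smooth $g>0$ and $\omega$, where $\omega(0)=0$ and $\omega'(0)=4/3$. Since $y_*$ is a simple zero, for a small fixed $y_1$ the function
\[
Y(\eta)-2\int_0^{y_1}y^{-1/2}(y+\omega(\eta))^{1/2}g(y,\eta)\,dy
\]
is smooth up to $\eta=0$. Differentiating under the integral, we get for small $\eta$ that $|Y'|\lesssim\log(1/\eta)$, $|Y''|\lesssim1/\eta$ and
\[
Y'''=\tfrac34(\omega')^3\int_0^{y_1}y^{-1/2}(y+\omega)^{-5/2}g\,dy+O(1/\eta)\approx\eta^{-2}.
\]
Where $|\eta+i\zeta_2|$ is large, the implicit function theorem gives $y=y(\eta,\zeta_2)$, with derivatives of order $l\le3$ bounded by $C|\eta+i\zeta_2|^{-1-l}$. For large $\eta$ we have $Y=\int y\,d\zeta_2$, so that $|Y^{(l)}|\lesssim\eta^{-l}$ for $l=1,2,3$. This proves \eqref{D}.

Let $H_1,H_2\ge C$. The travel time along the curve from $\zeta_2=H_1$ to $\zeta_2=-H_2$ is the $\eta$-derivative of the area between this arc and the imaginary axis. It therefore equals
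\[
H_1+H_2+D(\eta)-\int_{H_1}^\infty\rd_\eta y\,d\zeta_2-\int_{H_2}^\infty\rd_\eta y\,d\zeta_2 .
\]
For $\eta\gtrsim N^{-9}$, the time spent in $|\zeta_2|\le H_1$ is thus $O(H_1+\log N)$, which gives the integral bound. For $H_1,H_2\approx\Lambda$ the last two terms are $O(1/\Lambda)$ in $C^1$. In the coordinates $(\Psi,\zeta_2)$, the time-$2\Lambda$ map therefore fixes $\Psi$ and sends $\zeta_2$ to $\zeta_2-2\Lambda+D(\Psi)$, with an error $O(N^9/\Lambda)$ in $C^1$. At both ends, $\Psi-\zeta_1=O(1/\Lambda)$ in $C^1$. The two formulas now follow from \eqref{D}.
\end{proof}

\subsection{Passage through a screen}

Fix a continuous path $W$ on $[2t_0,T_0]$ such that
\begin{equation}\label{noise}
W(2t_0)=0,\qquad\sup\sqrt{2\nu}\,|W|\le\nu^{1/3}.
\end{equation}
By a \emph{trajectory} we mean an integral curve of the divergence-free field $\tilde v(t,x)=v(t,x+\sqrt{2\nu}W(t))$. Consider the points of $B(0,3/2)$ whose distance from each $z_a$ is at least the corresponding $b^2$. Near them $\nrm{\hat v}_{C^2}\le b_n^{-7}$, so at such points \eqref{vhat} gives
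\begin{equation}\label{vtilde}
\tilde v=\hat v+O(\nu^{1/4})\quad\text{in }C^1 .
\end{equation}
For two nearby trajectories $X$ and $X'$, let $\bfd$ be the column vector $(\vartheta(X')-\vartheta(X),\,r(X')-r(X))$.

\begin{lemma}\label{screen}
Let $j\le nJ$ and $t_*\in[2t_0,T_0/2]$. Let $\mathcal S_j(t_*)$ be the set of points of $\mathcal B$ with $r_j-2w\le r\le r_j-w$ at time $t_*$. It has an exceptional subset of measure $O(w/N)$ such that, if $X(t_*)\in\mathcal S_j(t_*)$ is not exceptional, the trajectory $X$ has the following properties.
\begin{itemize}
\item[(a)] At some later time $t_*'=t_*+O(w)$ we have $r_j+2w\le r(X)\le r_j+5w$, and $|X-X(t_*)|\lesssim w$ on $[t_*,t_*']$.
\item[(b)] There is a number $S$, with $N^4\le|S|\le N^{26}$, such that for every trajectory $X'$ with $|X'-X|(t_*')\le b^3$,
\[
\bfd(t_*)=\left[\begin{pmatrix}0&S\\0&0\end{pmatrix}+O(1)\right]\bfd(t_*').
\]
\end{itemize}
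\end{lemma}

\begin{proof}
We write $O_*(\delta)$ for a quantity bounded by $N^C\delta$, with $C$ independent of $A$. We take $A$ so large that each such quantity below is at most $N^{-300}$.

Fix $x_*\in\mathcal S_j(t_*)$, and let $\bfn$ be the radial unit vector at $x_*$. We work in $B(x_*,Nw)$. Let $U$ be the sum of $V$ and of the fields $u_\alp$ of all earlier generations. Those pairs are at distance at least $1/N$, so \eqref{sumfar} and \eqref{weak} give $\nrm U_{C^2}\lesssim1$ and $|\rd_tU|\lesssim N^3$. For the pairs $\alp$ of screen $j$ we have, wherever \eqref{vtilde} applies,
\begin{equation}\label{local}
\tilde v=U+u_\alp+O(b^{2/3})\quad\text{in }C^1\text{ on }\mathcal A_\alp .
\end{equation}
Outside these annuli, and near their edges, the same holds without $u_\alp$. Put
\[
c_*=\big(U(t_*,x_*)-\dot Z(t_*)\big)\cdot\bfn,\qquad t_*'=t_*+5w/c_* .
\]
By \eqref{twist} and \eqref{time}, $c_*\approx1$. On $[t_*,t_*']\times B(x_*,Nw)$, the vectors $U$ and $\dot Z$ and the radial direction are constant up to $O_*(\delta)$.

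\medskip
\emph{Step 1: a reference path.} Let $L=N^{120}$. We define a path $\bar X$, starting from $x_*$, that ignores close encounters. While $\bar X\in\mathcal A_\alp$, put $y_\alp=|\bar X-Z_\alp|-|q_\alp|$, and let $\varphi\in[-\pi,\pi]$ be the angle from $\bar X-Z_\alp$ to $q_\alp$. Then
\[
|\bar X-z_\alp|\approx|y_\alp|+|\varphi|.
\]
A \emph{turn} is a time interval in which $\varphi$ runs from $-\pi$ to $\pi$. It is \emph{close} if $|y_\alp|\le Lb$ at its beginning. We let $\bar X$ move with velocity $U$ during close turns, and with velocity $\tilde v$ at all other times.

Consider a turn that begins with $y_\alp=y$, where $|y|>Lb$. As long as $|y_\alp|\ge|y|/2$, the speed of $\bar X$ is $O(\Omega_\alp/L^2)$ by \eqref{far}. Hence $\dot\varphi\approx\Omega_\alp$, and
\begin{equation}\label{turn}
\int\sup_{B(\bar X,Lb/4)}|\nb^lu_\alp|\,dt\lesssim b^2|y|^{-1-l},\qquad l=0,1.
\end{equation}
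So $y_\alp$ changes by $O(h_\alp)\ll Lb$, and \eqref{turn} holds for the whole turn. By Lemma \ref{confine}, every turn lasts $h_\alp(1+O(b^{2/3}))$, and by \eqref{incr} it increases $y_\alp$ by
\begin{equation}\label{advance}
h_\alp\big(c_*+O_*(\delta)\big)+O(b/L).
\end{equation}
The last term is absent when $\bar X$ moves with velocity $U$.

Thus $y_\alp$ advances in steps comparable to $b/\Gamma$, and we can sum \eqref{turn}. For $l=0$ we find that the pairs of the screen displace $\bar X$ by $O(M\Gamma b\log(1/b))\ll\delta$ in total. So $\bar X$ stays within $O(w)$ of $x_*$, it crosses all $M$ orbits, and $|r(\bar X(t_*'))-r(x_*)-5w|\le w/2$. For $l=1$ we find
\begin{equation}\label{lip}
\int_{\text{outside close turns}}\ \sup_{B(\bar X,Lb/4)}|\nb\tilde v|\,dt\lesssim w+M\Gamma/L\lesssim N^{-113}.
\end{equation}

The close turns of each pair are consecutive, and there are $O(ML\Gamma)=O(N^{127})$ close turns in all. We number them by $\ell$ in the order of time. Let $\hat t_\ell$ be the instant in turn $\ell$ at which $\varphi=0$, and put $\xi_\ell=-y_\alp(\hat t_\ell)/b$. The computation \eqref{advance} also applies between two successive instants $\hat t_\ell$ of the same pair $(j,m)$, without the last term. Hence, up to errors $O_*(\delta)$, the numbers $\xi_\ell$ of this pair are consecutive terms of an arithmetic progression $\mathcal P_m$ with step
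\[
\frac{c_*h_\alp}b=\frac H{M^2+m}\approx N^{10},\qquad H:=\frac{4\pi c_*M^2}\Gamma\approx N^{44}.
\]
These terms lie in $[-2L,2L]$, and they include all terms in $[-L/2,L/2]$. We need no information on the offsets of the progressions.

\medskip
\emph{Step 2: the total shear.} Let $\Sigma(\xi)=\sum_\ell D'(\xi-\xi_\ell)$. We claim that for all $\xi\in[0,H]$ outside a set of measure $O(H/N)$,
\begin{equation}\label{good}
\min_\ell|\xi-\xi_\ell|\ge N^{-8},\qquad|\Sigma(\xi)|\ge2N^4 .
\end{equation}
There are $O(N^7H)$ points $\xi_\ell$ in $[-1,H+1]$, which settles the first condition.

Let $\chi_m$ be the indicator of the $N^{-6}$-neighbourhood of $\mathcal P_m$, viewed as a random variable on $[0,H]$. Its mean is $\approx N^{-16}$, and its $l$-th harmonic has a coefficient $O(1/|l|)$. For $m\ne m'$ we have $\gcd(M^2+m,M^2+m')<M$. So the $l$-th common frequency of $\chi_m$ and $\chi_{m'}$ is a harmonic of order at least $|l|M$ for both, and their covariance is $O(M^{-2})$ by Parseval's identity. Thus $\sum_m\chi_m$ has mean $\approx N$ and variance $O(N)$. Also, $\sum_\ell(1+|\xi-\xi_\ell|^2)^{-1}$ has mean $O(N^7)$. By the inequalities of Chebyshev and Markov, outside a set of measure $O(H/N)$ we have
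\begin{equation}\label{typical}
\min_\ell|\xi-\xi_\ell|\le2N^{-6},\qquad\sum_\ell\frac1{1+|\xi-\xi_\ell|^2}\le N^8 .
\end{equation}

The part of $[0,H]$ where $0<\min_\ell|\xi-\xi_\ell|\le2N^{-6}$ is a union of $O(N^7H)$ intervals of length at most $4N^{-6}$. If one of them contains a point satisfying \eqref{typical}, then \eqref{D} gives $\Sigma'\ge cN^{12}-CN^8$ throughout it. The inequality $|\Sigma|<2N^4$ then holds only on a subinterval of length $O(N^{-8})$. This proves the claim.

For $\xi$ satisfying \eqref{good}, summing over each progression gives
\begin{equation}\label{sums}
\sum_\ell|\xi-\xi_\ell|^{-1}\lesssim N^{25},\qquad\sum_\ell|\xi-\xi_\ell|^{-2}\lesssim N^{33}.
\end{equation}

\medskip
\emph{Step 3: the true trajectory.} Let $\xi$ satisfy \eqref{good}, let $X(t_*)=x_*+b\xi\bfn$, and put $\Xi=(X-\bar X)/(b\bfn)\in\mathbb C$. We show by induction that, outside close turns,
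\begin{equation}\label{ind}
|\re\Xi-\xi|\le N^{-50},\qquad|\Xi|\le N^{45}.
\end{equation}
While this holds, \eqref{lip} bounds the total variation of $\Xi$ outside close turns by $O(N^{-68})$.

In the close turn $\ell$ we use the time $s=\Omega_\alp R_\alp(t-\hat t_\ell)/b$. For $|s|\ge\Lambda$ we have $|X-z_\alp|\gtrsim b|s|$, as long as $|\Xi|\le2N^{45}$. By \eqref{far} and \eqref{local}, this part of the turn changes $\Xi$ by $O(N^{-300})$, and it contributes $O(N^{-300})$ to $\int\sup_{B(X,b^2)}|\nb\tilde v|\,dt$.

For $|s|\le\Lambda$, Lemma \ref{confine} and \eqref{ode} give
\[
q_\alp=R_\alp\bfn+O_*(\delta),\qquad z_{\alp\pm}-\bar X=b\bfn\big(\xi_\ell+is\pm1+O_*(\delta)\big).
\]
Put $\zeta=\Xi-\xi_\ell-is$. As long as $|\zeta\pm1|\gtrsim1$ and $|\zeta|\lesssim\Lambda$, the cores act as point vortices, and
\[
u_\alp(X)=\frac{i\bfn\Gamma_\alp R_\alp}b\Big(\frac1{\bar\zeta+1}-\frac1{\bar\zeta-1}+O_*(\delta)\Big).
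\]
The same holds for the first derivatives in $\zeta$. By \eqref{local}, the equation of motion is therefore
\begin{equation}\label{model}
d\zeta/ds=\mathcal F(\zeta)+O_*(\delta),
\end{equation}
with the error measured in $C^1$. Let $\eta_\ell=\re\zeta(-\Lambda)=\xi-\xi_\ell+O(N^{-50})$. By \eqref{good}, Lemma \ref{scatter} applies to the unperturbed solution with the same value at $s=-\Lambda$. Near that solution we have $|\nb\mathcal F|+|\nb^2\mathcal F|\lesssim(1+|\zeta|)^{-3}$, so Gr\"onwall's inequality loses only a factor $N^C$. Hence the two solutions, and the propagators of their linearized equations, differ by $O_*(\delta)$.

The whole turn thus changes $\Xi$ by $iD(\eta_\ell)+O(N^{-270})$. The main terms are imaginary, and $\sum|D(\eta_\ell)|\lesssim N^{25}$ by \eqref{D} and \eqref{sums}. The errors add up to $O(N^{-143})$. This closes the induction \eqref{ind} and proves (a).

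\medskip
\emph{Step 4: neighbouring trajectories.} The difference $X'-X$ solves a linear equation, whose matrix is the mean of $\nb\tilde v$ over the segment $[X,X']$. As long as $|X'-X|\le b^2$, estimate \eqref{lip} and the estimates of Step 3 apply to this matrix. In the frame $(\bfn,i\bfn)$, the propagator is then a product of the shears $\mathsf S(D'(\eta_\ell))$ and of matrices whose distances from the identity add up to $O(N^{-113})$. Every partial product of the shears has norm $O(N^{25})$. Expanding the product and using \eqref{sums}, we see that the propagator from $t_*$ to $t_*'$ equals
\[
\mathsf S\Big(\sum_\ell D'(\eta_\ell)\Big)+O(N^{50-113})=\mathsf S(\Sigma(\xi))+O(N^{-17}).
\]
The propagators between intermediate times, in either direction, are bounded by $N^C$. So the condition $|X'-X|\le b^2$ does propagate backwards from $|X'-X|(t_*')\le b^3$. We now invert and pass to polar coordinates, which adds errors $O_*(\delta)$. This gives (b) with $S=-\Sigma(\xi)/r_j$.

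Finally, each ray from $Z(t_*)$ meets $\mathcal S_j(t_*)$ in an interval. We cover it by consecutive segments $[x_*,x_*+bH\bfn]$ of total length at most $2w$. A fraction $O(1/N)$ of each segment is exceptional, and integration over the rays completes the proof.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Keep a path $W$ satisfying \eqref{noise} fixed. Call a point of $\mathcal B$ \emph{free} if $r\notin[r_j-w/2,\,r_j+3w/2]$ for every screen $j\le nJ$. At free points, \eqref{vtilde} holds and $\hat v=V+O(b_1^{2/3})$ in $C^3$. By \eqref{twist} and \eqref{time}, the radial velocity $\dot r=(\tilde v-\dot Z)\cdot e^{i\vartheta}$ satisfies there
\begin{equation}\label{free}
2c_0\le\dot r\le C,\qquad2c_0\le|\rd_\vartheta\dot r|\le C .
\end{equation}

For each screen, apply Lemma \ref{screen} at the times in $2t_0+cw\mathbb N$ up to $T_0/2$, with $c$ small. There are $O(1/w)$ such times. Call a trajectory \emph{good} if it starts in $\supp\phi_0$ at time $2t_0$ and avoids all the resulting exceptional sets. The flow preserves area, so the remaining starting points in $\supp\phi_0$ have measure $O(\sum_j\tau_j)=O(\tau_*)$.

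Let $X$ be good. By \eqref{free}, Lemma \ref{screen}(a) and induction on $j$, it stays within $O(T_0)$ of $x_0$ and crosses the screens in order, all before $T_0/2$. More precisely, it lies in $\mathcal S_j(t_j)$ at one of the chosen times $t_j$, and it leaves screen $j$ at the corresponding time $t_j'$, with a coefficient $S_j$. Outside the intervals $[t_j,t_j']$ it is free, and $t_{j+1}-t_j'\approx\tau_j$.

Let $X'$ be the trajectory with $X'(T_0)=X(T_0)+\varsigma x_0$, where $\varsigma>0$ is small. We follow $\bfd$ backwards in time. Assume for the moment that on each free stretch $|X'-X|\le b^3$, for the parameters $b$ of the adjacent screens. With $\tau_0=\tau_1$, put
\[
\bfp_j=\big(\bfd_1(t_j),\ \tau_{j-1}^{-2}\bfd_2(t_j)\big).
\]
On a free stretch, $\bfd$ solves the equation linearized along $X$, with an error $O(|X'-X|+\nu^{1/4})$ in the coefficients. For the last screen $j=nJ$ this gives $\bfd(t_j')=\varsigma(\mathbf e+O(\tau_j))$, where $\mathbf e=(0,1)+O(T_0)$ depends only on $X$. By Lemma \ref{screen}(b),
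\[
\bfp_{nJ}=\varsigma\rho_{nJ}\big((1,0)+O(\tau_{nJ})\big),\qquad\rho_{nJ}=S_{nJ}\mathbf e_2 .
\]

For $j<nJ$, the propagator from $t_{j+1}$ back to $t_j'$ is the identity up to $O(\tau_j)$. Its lower left entry is $g_j+O(\tau_j^2)$, where $g_j=-\int_{t_j'}^{t_{j+1}}\rd_\vartheta\dot r\,dt$ is computed along $X$. By \eqref{free}, $|g_j|\approx\tau_j$. We combine this with Lemma \ref{screen}(b), and use $|S_j|\ge\tau_j^{-4}$ and $\tau_{j-1}\ge\tau_j$. The result is
\[
\bfp_j=\rho_j\left[\begin{pmatrix}1&0\\0&0\end{pmatrix}+O(\tau_j)\right]\bfp_{j+1},\qquad\rho_j=S_jg_j .
\]
Each $\rho_j$ depends only on $X$, and $|\rho_j|\ge\tau_j^{-2}$. Multiplying these relations gives
\begin{equation}\label{product}
\bfp_j=\varsigma\rho_j\cdots\rho_{nJ}\big((1,0)+O(\tau_*)\big).
\end{equation}
The first free stretch then yields a number $\rho_0=1+O(T_0)$, depending only on $X$, such that
\begin{equation}\label{phase}
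(ix_0)\cdot(X'-X)(2t_0)=\varsigma\rho_0\cdots\rho_{nJ}\big(1+O(\tau_*)\big).
\end{equation}

We now restrict $\varsigma$ to
\[
0\le\varsigma\le\varsigma_X:=\frac{2\pi}{\lambda|\rho_0\cdots\rho_{nJ}|}.
\]
The factors of generation $k$ have a product of size at least $N_k^{2J}$. By \eqref{scales} and $\lambda=b_1^{-4}$, we get $\varsigma_X\le\nu_{n+1}^3\le\nu^3$, and \eqref{product} gives
\[
|\bfp_j|\lesssim\lambda^{-1}|\rho_1\cdots\rho_{j-1}|^{-1}\le b^4,
\]
where $b$ belongs to screen $j$. On the free stretch preceding $t_j$ the separation is $O(|\bfp_j|)$, and on the last one it is $O(\varsigma)$. Our provisional assumption therefore holds, by downward induction on $j$. Moreover $|X'-X|(2t_0)\lesssim1/\lambda$, so that by \eqref{phase},
\begin{equation}\label{osc}
\theta_0(X'(2t_0))=\phi_0(X(2t_0))\cos\big(\lambda(ix_0)\cdot X(2t_0)\pm2\pi\varsigma/\varsigma_X\big)+O(\tau_*).
\end{equation}

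Let $\Phi$ be the flow of $\tilde v$ from $2t_0$ to $T_0$, and put
\[
\Theta(x)=\theta_0(\Phi^{-1}(x))\,\theta\big(T_0,x+\sqrt{2\nu}W(T_0)\big).
\]
We have $|\Theta|\le1$. By \eqref{smooth}, the second factor varies by $O(\nu)$ along the segment $X(T_0)+[0,\varsigma_X)x_0$. By \eqref{osc}, the mean of $\Theta$ over this segment is $O(\tau_*)$.

Choose a compact set $\mathcal K$ of endpoints of good trajectories such that $\Phi(\supp\phi_0)\setminus\mathcal K$ has measure $O(\tau_*)$. On each line parallel to $x_0$, take the segment attached to the first point of $\mathcal K$, then the segment attached to the first point of $\mathcal K$ not yet covered, and so on. The process ends, since $\varsigma_X$ is bounded from below for fixed $n$. These segments are disjoint and cover $\mathcal K$ on that line. Off them, $\Theta$ vanishes except on $\Phi(\supp\phi_0)\setminus\mathcal K$. By Fubini's theorem,
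\begin{equation}\label{small}
\Big|\int\Theta\,dx\Big|\lesssim\tau_* .
\end{equation}

Finally, let $W$ be a Brownian motion started at time $2t_0$. Then \eqref{noise} fails with probability $O(\nu^\infty)$. The map $\Phi+\sqrt{2\nu}W(T_0)$ is the flow of $dX=v\,dt+\sqrt{2\nu}\,dW$, whose Fokker-Planck equation is \eqref{AD}. Using \eqref{layer}, the fact that $\Phi$ preserves area, and \eqref{small}, we obtain
\[
\nrm{\theta(T_0)}_{L^2}^2=\mathbb E\int\theta(2t_0,x)\,\theta\big(T_0,\Phi(x)+\sqrt{2\nu}W(T_0)\big)\,dx=\mathbb E\int\Theta\,dx+O(\nu)\lesssim\tau_* .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\tau_*\le2J/N_1$ and $\nrm{\theta_0}_{L^2}\approx1$, we can fix $N_1$ so that Proposition \ref{prop} gives $\nrm{\theta(T_0)}_{L^2}^2\le\frac\kappa2\nrm{\theta_0}_{L^2}^2$. We then take the datum $(v_0,\mathsf a\theta_0)$, with $\mathsf a$ so large that $v_0$ carries less than the fraction $\kappa/2$ of the energy. The horizontal energy does not increase. So whenever the proposition applies, at most the fraction $\kappa$ of the total energy remains at time $T_0$.

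By \eqref{L2} and \eqref{scales}, $\nrm{v_0-v_{0,n}}_{L^2}\le\nu_n^{30}$. The proposition therefore applies to the fixed datum $v_0$ with $\nu=\nu_n$, for every $n$. This is case (i). For case (ii), given $\nu\in(\nu_{n+1},\nu_n]$, we replace $v_0$ by a mollification of $v_{0,n}$ that is within $\nu^{30}$ of $v_{0,n}$ in $H^s$. We also replace $\mathsf a$ by $\mathsf a_\nu\to\mathsf a$, so that the total energy is unchanged. The resulting data are smooth and converge in $H^s$, and the proposition applies for every small $\nu$.

It remains to normalize. Let $\mathsf m^{-2}$ be the mean square of the datum, and let $\mu$ be a multiple of $20$ with $\mathsf m\mu T\ge T_0$. Then $\mathsf m\,u(\mathsf m\mu t,\mu x)$ solves \eqref{NS} on $\bbT^3$ with viscosity $\mathsf m\nu/\mu$. Its datum has norm $1$ in $L^2$, and its squared norm at time $T$ is at most $\kappa$. Now \eqref{anomaly} follows from \eqref{balance}. For the heat flow, Parseval's identity gives
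\[
\nu\int_0^T\nrm{\nb u^{\nu,heat}}_{L^2}^2\,dt=\frac12\sum_{l\in\mathbb Z^3}\big(1-e^{-8\pi^2\nu T|l|^2}\big)\big|\widehat{u_0^\nu}(l)\big|^2\lesssim(\nu T)^s\nrm{u_0^\nu}_{H^s}^2,
\]
which is \eqref{heat}.
\end{proof}

\end{document}
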